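# A uniform bound on the number of Heegaard splittings and unknotting tunnels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of isotopy classes of genus $g$ Heegaard splittings of a finite-volume hyperbolic 3-manifold is bounded by a constant depending only on $g$. Consequently there is an absolute bound on the number of unknotting tunnels of a knot in $S^3$. We also bound the number of essential surfaces of given Euler characteristic in terms of the Heegaard genus.

## 1. Introduction

A *hyperbolic manifold* here is a compact connected orientable 3-manifold whose interior has a complete hyperbolic metric of finite volume. Surfaces are compact, orientable and properly embedded. A surface in a hyperbolic manifold is *essential* if it is incompressible and every component has $\chi<0$.

Kobayashi [Ko] proved that a two-bridge knot has at most six unknotting tunnels up to isotopy. A torus knot has at most three [BRZ], and a satellite knot at most four [MS]. A splitting of large distance is the only one of its genus [STo]. These results concern special families.

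In general, a fixed hyperbolic manifold has finitely many splittings of each genus. This form of Waldhausen's conjecture is due to Johannson [Jo] and Li [Li], with algorithmic versions in [La, CGK]. Splittings of Dehn fillings of a fixed manifold are controlled in [MR, FP]. For essential surfaces, Lackenby and Tsvietkova [LT] recently obtained the bound $(c_1\operatorname{vol}M)^{c_2|\chi|}$.

These bounds depend on the manifold or on its volume, and volume is unbounded already among two-bridge knots. To my knowledge, no bound independent of the manifold was known, even in genus two.

**Theorem A.** For every $g$ there is $C(g)$ such that every hyperbolic manifold has at most $C(g)$ Heegaard splittings of genus $g$, up to isotopy.

**Theorem B.** For all $g,c$ there is $C(g,c)$ such that every hyperbolic manifold of Heegaard genus at most $g$ contains at most $C(g,c)$ essential surfaces with $|\chi|\le c$, up to isotopy.

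**Corollary C.** There is a constant $C$ such that every knot in $S^3$ has at most $C$ unknotting tunnels, up to isotopy.

*Proof.* Isotopy classes of tunnels correspond to isotopy classes of genus two splittings of the exterior [Ko, §1]. Theorem A covers hyperbolic knots. The unknot has one tunnel, and [BRZ, MS] cover the remaining knots. ∎

Hyperbolicity cannot be dropped from Theorem A, since a toroidal manifold can have infinitely many splittings of one genus [BD]. The proof is not effective. In particular, it does not decide whether $C=6$.

**Method.** We work with a sequence of manifolds and divide each into cells. Min-max theory moves a surface so that it meets boundedly many edges at each stage. We stop at a moment when the surface consists of pieces near a set of cells chosen in advance, together with distant pieces that can be counted by induction.

The labelling arguments descend from Rubinstein–Scharlemann [RS], as in [Ko]. Combining bounded-area isotopies with the removal of inessential disks is an idea from [CGK].

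## 2. Results used

**(R1) Disjoint surfaces** [ES, Theorem 2]. In a hyperbolic manifold of Heegaard genus at most $g$, the number of disjoint, pairwise nonparallel, connected essential surfaces with $|\chi|\le c$ is bounded in terms of $g,c$.

**(R2) Drilling.** Fix a small $\varepsilon>0$. A geodesic link of small enough total length has hyperbolic complement. The complement of its $\varepsilon$-Margulis tubes is then 2-bilipschitz to the complement of the corresponding $\varepsilon$-cusps [BB].

If a slope of length greater than $2\pi(2g-1)$ is filled, the core is isotopic into any genus $g$ Heegaard surface [FP, Theorem 1.1]. The unfilled manifold then has Heegaard genus at most $g+1$. (That paper assumes the Pitts–Rubinstein theorem, since proved in [KLS].)

**(R3) Balls** [BCW]. An embedded hyperbolic ball of radius $r$ in a closed hyperbolic manifold of Heegaard genus $g$ satisfies $\cosh r\le 2g$. The cusped case follows by Dehn filling.

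**(R4) Min-max.** Let a finite group $G$ act by orientation-preserving isometries on a closed hyperbolic manifold. Let $\Sigma_t$, $0\le t\le1$, be an isotopy of closed $G$-invariant surfaces of total genus $\gamma$, transverse to the singular set. Then there is a path of equivariant diffeomorphisms $\psi_t$, with $\psi_0=\psi_1=\mathrm{id}$, such that
$$\operatorname{area}\psi_t(\Sigma_t)\le\max\{\operatorname{area}\Sigma_0,\operatorname{area}\Sigma_1,4\pi\gamma\}+1 .$$

Indeed, a width exceeding both end areas is the area of a minimal surface with multiplicities. The genus bound with multiplicities and Gauss–Bonnet bound this area by $4\pi\gamma$. For trivial $G$ see [CGK, Theorems 2.1 and 2.2]. The equivariant theory is Ketover's: see [K1, Theorem 1.3] and, for prescribed ends, [K2, Theorem 3.2 and Remark 3.6]. See also [WWZ].

**(R5) Least area** [FHS]. An incompressible surface with essential boundary in a hyperbolic manifold, connected or not, is isotopic to one with totally geodesic ends and with area bounded in terms of its topology. (Straighten a triangulation, then pass to least-area representatives in a deep truncation of the cusps.)

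**(R6) Homotopy and isotopy** ([Wa, §5] and the annulus theorem [JS]). Let $E$ be compact and irreducible, and let $P\subset\partial E$ be a $\pi_1$-injective union of annuli and tori. Suppose that every $\pi_1$-injective annulus with boundary in $P$ is parallel into $P$. For $\pi_1$-injective surfaces with essential boundary in $P$:

- (a) freely homotopic connected surfaces with $\chi<0$ are isotopic;
- (b) a surface whose components have $\chi<0$ or are parallel into $P$ is determined by the isotopy classes of its components, up to a number of possibilities bounded in terms of its topology.

**(R7) Characteristic regions** [Bo, CG]. Call the sides of a surface $+$ and $-$. A *$+$curve* is the boundary of a compressing disk on the $+$ side, and similarly for $-$. A connected surface $Y$ in an irreducible manifold $V$ is *strongly irreducible* if it has curves of both signs and every $+$curve meets every $-$curve. If $Y$ is closed, we also require $\pi_1Y\to\pi_1V$ to be nontrivial.

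Thicken such a $Y$, compress maximally on both sides, and fill the resulting spheres with balls. The resulting region $N(Y)$ is unique up to isotopy fixing $Y$, and its frontier $\operatorname{Fr}N(Y)$ is incompressible.

**(R8) Heegaard theory.** For $F$ closed, an irreducible Heegaard surface of $F\times I$ is a level, or two levels joined by a vertical tube [ST1].

An irreducible genus $g$ splitting of a hyperbolic manifold is an amalgamation of a generalized splitting with incompressible thin levels. Each component of a thick level is strongly irreducible, or is a level of a product piece [ST2]. The number and genera of these components can be bounded in terms of $g$. A generalized splitting determines its amalgamation up to isotopy [La, §3].

## 3. The setting

### Sequences

Fix $g$, a sequence $M_n$ of hyperbolic manifolds of Heegaard genus at most $g$, and a nonprincipal ultrafilter $\omega$ on $\mathbb N$. We suppress $n$. A surface, cell or number in $M$ means a sequence of such objects, and a statement is true if it holds for $\omega$-almost all $n$. A number is **finite** if it is bounded independently of $n$. **Countable** refers to the actual cardinality of a set of sequences modulo $\omega$.

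If sets $A_n$ satisfy $|A_n|\ge n$, there are uncountably many sequences $x_n\in A_n$ modulo $\omega$. Indeed, given sequences $x^1,x^2,\dots$, choose $y_n\notin\{x^1_n,\dots,x^{n-1}_n\}$. Therefore:

> To bound a number of isotopy classes uniformly, it suffices to show that every such $M$ has only countably many.

In proving countability we may fix the value of any finite integer.

### Cells

Choose a small Margulis constant, so that the components of the thin part are at distance at least 10 from each other. A *tube* $T$ is a component that is a cusp or has core shorter than $\ell$. Here $\ell=\ell(g)$ is so small that tubes have radius at least 10 and (R2) applies to any single core. Cusps are compactified as torus $\times\,I$.

For $s=0,1,2,3$, let $T_s$ be the set of points of depth at least $3-s$ in $T$. The complement of the $T_0$ has bounded geometry. Triangulate it so that the tori $\partial T_s$ are full subcomplexes and the tetrahedra are uniformly bilipschitz to a standard one. Take their diameters less than $\delta$, where $100\delta$ is less than 1 and less than the injectivity radius there.

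The *level $s$ cells* are the $T_s$ and the tetrahedra outside them. The *weight* of a surface at level $s$ is its number of intersections with the edges of these tetrahedra.

A tube is **deep** if it is a cusp or its core length tends to 0 along $\omega$. All other cells are *non-deep*. For a set $Z$ of tubes put
$$M_Z=M\setminus\bigcup_{T\in Z}\operatorname{int}T_0 .$$
In $M_Z$, the level 2 cell belonging to $T\in Z$ is the collar $T_2\setminus\operatorname{int}T_0$. We use four facts.

**(G1)** A non-deep cell meets finitely many cells.

**(G2)** On $\partial T_s$, every point lies on an essential loop of finite length. Curves of finite length have countably many slopes, and the trivial ones bound disks of finite diameter. If $T$ is deep, the essential ones have infinite order in $\pi_1M$, because a meridian does not have finite length.

**(G3)** If $Z$ is a single tube or a finite set of deep tubes, then $M_Z$ is hyperbolic with finite Heegaard genus. In the second case its complete metric can be taken uniformly bilipschitz to that of $M$ outside the $T_1$, $T\in Z$. This follows from (R2), drilling one core at a time.

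**(G4)** Every non-deep level 2 cell lies in a connected finite union of such cells whose fundamental group has nonabelian image in $\pi_1M$.

To see (G4), take the geometric limit based in the cell. It is nonelementary by (R3), since elementary manifolds contain arbitrarily large embedded balls. So there are two noncommuting loops of finite length. Push them radially out of the deep tubes.

### Quiet sets and cleaning

Let $\Sigma$ be a surface and $Q$ an open set. Call $Q$ **quiet** if every loop in $\Sigma\cap Q$ that is null-homotopic in $Q$ is null-homotopic in $\Sigma$. A cell is quiet if its interior is.

A **$+$disk in $Q$** is a map of a disk into $Q$ whose boundary is an essential loop of $\Sigma$, which leaves $\Sigma$ on the $+$ side, and which otherwise meets $\Sigma$ transversely in loops trivial in $\Sigma$. Define $-$disks likewise.

**Lemma 1.** $Q$ is quiet if and only if it contains no disk of either sign. If $Q$ contains a $\pm$disk, then the component of $\Sigma\cap Q$ containing its boundary contains a $\pm$curve.

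*Proof.* For the first claim, take an innermost essential intersection loop in a null-homotopy. For the second, replace the subdisks bounded by interior intersection loops by null-homotopies in $\Sigma$. Apply the loop theorem in the ambient manifold cut along $\Sigma$, relative to the kernel of the map to $\pi_1\Sigma$. ∎

A *trivial surgery* replaces a disk of $\Sigma$ by a disk $D$ with the same boundary and with $D\cap\Sigma=\partial D$. In an irreducible manifold, this preserves the isotopy class of a connected surface not contained in a ball.

A connected surface with $\chi<0$ is **clean** if it meets no face in a closed curve and meets each cell in a surface incompressible in that cell. Its pieces are then disks in tetrahedra, and disks and annuli in tubes. Their number is at most a constant times the weight. For finite weight, the intersection with the faces determines them up to finitely many possibilities.

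**Lemma 2.** Let $\Sigma$ be connected with $\chi<0$, and suppose that all cells are quiet. Then trivial surgeries make $\Sigma$ clean without increasing its weight. Their effect is to replace disjoint disks of $\Sigma$ by *caps*, each in the interior of one cell. If the complement of a union of cells is quiet, it remains quiet.

*Proof.* A closed curve in a face is trivial in $\Sigma$. So is the boundary of a compressing disk for a piece in a cell. Surger along such curves, innermost first, keeping them off earlier caps. Each surgery reduces the number of components of intersection with the faces, so the process stops. For the last claim, homotope loops off the caps. ∎

### Chains

Let $Z$ be a finite set of deep tubes. Use level 2, or level 0 if $Z=\emptyset$. A surface in $M_Z$ is *controlled* if it has finite weight and, in the complete metric, finite area and totally geodesic ends.

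A **chain of weight $W$** is a sequence $Y_0,\dots,Y_m$ of surfaces of weight at most $W$, each carried to the next by an ambient isotopy moving points less than $\delta$. The number $m$ need not be finite.

**Lemma 3.** Let $Y\subset M_Z$ be connected, with essential boundary and finite $\chi<0$.

1. If $Y$ is clean and of finite weight, a cell-preserving isotopy makes it controlled.
2. $Y$ is isotopic to a controlled surface. If $Y$ has a $\pm$curve, this surface can be chosen to have a $\pm$disk in a tetrahedron.
3. Any isotopy between controlled positions of $Y$ can be replaced by a chain of finite weight, with the same identification of sides.

*Proof.* A surface of finite area acquires finite weight after an isotopy moving points less than $\delta/3$. This is the usual averaging over small local translations, with constants that are uniform by bounded geometry.

(1) Only the annuli in deep tubes need comment. Run them radially inward until the level torus has area at most 1, and close them up there, or let them run out the cusp.

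(2) Compress $Y$ maximally, beginning with the given curve. Apply (R5), shrink any spheres, and perturb to finite weight. Restore the compressions, in reverse order, as thin tubes missing the edges. A thin finger move drags a meridian disk of the last restored tube into a tetrahedron.

(3) Fix $n$. Fill each boundary torus of $M_Z$ with cone angle $2\pi/k$, along the slope of $\partial Y$ where there is one. For large $k$ the result is a closed hyperbolic orbifold, nearly isometric to $M_Z$ on any prescribed compact part of its interior.

Cap off the isotopy with meridian disks. This changes the end areas by at most 1. Lift to a finite regular manifold cover with deck group $G$. The lifted surfaces have total genus at most $|G||\chi(Y)|$. Apply (R4) and pass back to the quotient. We obtain an isotopy, transverse to the singular locus, with areas bounded independently of $n$.

Remove a neighbourhood of the singular locus, so thin that every surface in the isotopy meets it in meridian disks. This gives an isotopy in $M_Z$. By (G3), it has finite area near the edges being counted. Sample it finely and perturb each intermediate surface. ∎

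## 4. Incompressible surfaces

In this section all cells are at level 2. For a finite set $X$ of cells, let $Z(X)$ be the set of its deep members and $B(X)$ the union of the others. Put
$$E(X)=M\setminus\Big(B(X)\cup\bigcup_{T\in Z(X)}\operatorname{int}T_2\Big),\qquad U(X)=M_{Z(X)}\setminus B(X).$$
Let $P(X)$ be the part of $E(X)$ on the tori $\partial T_2$, $T\in Z(X)$. Surfaces in $E(X)$ are required to have essential boundary in $P(X)$. We extend them vertically through the collars when we view them in $U(X)$.

Call $X$ **admissible** if:

- each component of $B(X)$ has nonabelian image in $\pi_1M$;
- for $T\in Z(X)$, each component of $B(X)\cap\partial T_2$ contains an essential curve.

By (G4) and (G2), any finite $X$ becomes admissible after attaching finitely many non-deep cells to $B(X)$.

**Lemma 4.** If $X$ is admissible, then (R6) applies to $E(X)$. Connected $\pi_1$-injective surfaces in $E(X)$ with $\chi<0$ are $\pi_1$-injective in $U(X)$. Two of them that are homotopic in $U(X)$ are isotopic in $E(X)$.

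*Proof.* We regard $E(X)$ as compact by removing a regular neighbourhood of $B(X)$, and we ignore disk components of $P(X)$. By the second condition, $P(X)$ injects into $\pi_1M_{Z(X)}$.

In $M_{Z(X)}$, spheres bound balls and incompressible annuli are boundary-parallel. By the first condition, these balls and parallelisms contain no component of $B(X)$. So (R6) applies.

The space $U(X)$ is $E(X)$ with collars attached along $P(X)$. This gives a graph of groups with abelian edge groups. Vertex groups inject, and a nonabelian subgroup of a vertex group fixes only one vertex of the Bass–Serre tree. Hence a conjugacy in $\pi_1U(X)$ between two of our surfaces takes place in $\pi_1E(X)$. Now apply (R6a). ∎

### Old and new cells

Given a finite set $X$, the **old** cells form the smallest set that contains $X$ and contains every cell meeting one of its non-deep members. The other cells are **new**.

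By (G1) there are countably many old cells. Every finite set of old cells lies in an admissible set of old cells. A cell at finite distance from a non-deep old cell is old.

Let $Z\subset Z(X)$, and let $\Sigma\subset M_Z$ be clean, of finite weight, with essential boundary. Remove the old deep tubes. Each remaining component of $\Sigma$ lies entirely in old cells or entirely in new cells.

Consider a component of the second kind. A boundary curve of it that is trivial on its torus bounds a disk of $\Sigma$ inside the tube. Add these disks to the component and push them just outside the tubes. By (G2), the result still has finite weight and lies in new cells. Call it a **new piece**. Its boundary curves are essential in $\Sigma$, again by (G2).

The *complexity* of a connected surface is $\xi=3\cdot\text{genus}+\#(\text{boundary curves})$. A new piece has smaller complexity than $\Sigma$, unless its complement in $\Sigma$ is a collar of $\partial\Sigma$. We prove the following statement by induction on $c$.

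> **$(I_c)$** For every admissible $X$, the connected $\pi_1$-injective surfaces in $E(X)$ with finite weight, $\chi<0$ and $\xi\le c$ fall into countably many isotopy classes.

**Lemma 5.** Assume $(I_c)$. Fix a finite $X$ and $Z\subset Z(X)$. Consider the surfaces $\Sigma\subset M_Z$ as above whose new pieces have $\xi\le c$ and are $\pi_1$-injective in $E(X)$. They fall into countably many classes under isotopies that preserve each non-deep cell of $X$.

*Proof.* Choose an admissible set $X'\supset X$ of old cells that includes all old cells met by $\Sigma$. There are countably many choices, so fix $X'$.

Up to cell-preserving isotopy, there are countably many possibilities for $\Sigma\cap B(X')$. The new pieces are $\pi_1$-injective in $E(X')$. Those with $\chi<0$ have countably many classes by $(I_c)$. The others are boundary-parallel annuli, and have countably many slopes. By (R6b), the union of the new pieces has countably many classes in $E(X')$. Isotopies of this union extend to $M_Z$, fixing $B(X')$.

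The rest of $\Sigma$ consists of finitely many disks and annuli in deep tubes. These have finitely many possibilities once $\Sigma$ is fixed outside those tubes. ∎

**Proposition 6.** $(I_c)$ holds for all $c$.

*Proof.* It is vacuous for $c\le2$. Assume $(I_{c-1})$ and fix an admissible $X$. Write $Z,B,E,U$ for its associated sets.

Choose a maximal family $\mathcal F$ of disjoint, pairwise nonisotopic, clean surfaces in $E$ that have finite weight, have $\xi\le c$, and are essential in $M_Z$. This family is finite. Indeed, it has finitely many parallelism classes in $M_Z$, by (R1) and (G3). Moreover, the product between two consecutive members of one class must contain a component of $B$.

Let $X_1$ consist of $X$ and the cells met by $\mathcal F$. Define old and new using $X_1$.

Let $Y$ be as in $(I_c)$, with $\xi(Y)=c$. All cells are quiet, so we may clean $Y$ within $E$. If all its new pieces have $\xi<c$, then Lemmas 5 and 4 give countably many possibilities for $Y$.

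Otherwise one new piece has only peripheral boundary curves. These lie on tubes of $Z$, because nontrivial curves in different tubes are not homotopic in $M$. Since $Y\subset E$, this piece is all of $Y$. So we may assume that $Y$ lies in new cells and is clean. It is then disjoint from $\mathcal F$. If it is essential in $M_Z$, it is isotopic in $E$ to a member of $\mathcal F$.

It remains to treat the case where $Y$ lies in new cells and compresses in $M_Z$. Lemma 3 gives a chain $Y=Y_0,\dots,Y_m$ of finite weight $W$ such that some cell is not quiet for $Y_m$. Fix $W$. We follow the chain until it comes near $B$ in an essential way.

Put $B_0=B$. Let $B_{r+1}$ be the union of $B_r$ and the tetrahedra meeting it. Call a connected subsurface *full* if its fundamental group surjects onto that of the surface.

*Claim.* Suppose that $Y_j\setminus B_W$ has a full component. Then the inclusion of this component into $U$ factors through a homomorphism $\rho_j\colon\pi_1Y_j\to\pi_1U$. If $\rho_j$ is injective, then all cells are quiet for $Y_j$.

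Consider the faces separating $B_r$ from the other tetrahedra. For different $r$ these faces are disjoint. So for some $r\le W$, the surface $Y_j$ misses all their edges. Each component of $Y_j\cap\operatorname{Fr}B_r$ is then a closed curve in a face or on the boundary of a tube.

Let $K$ be the full component of $Y_j\setminus B_r$. The kernel of $\pi_1K\to\pi_1Y_j$ is normally generated by the frontier curves of $K$ that are trivial in $Y_j$. Each of these pushes into a single cell outside $B_r$. Cells inject into $\pi_1M_Z$, so the curve dies in that cell, and hence in $U$. This defines $\rho_j$.

Now take a loop of $Y_j$ in the interior of a cell, null-homotopic there. It lies in $K$ or misses $K$. In the first case $\rho_j$ kills it. In the second case it is trivial or peripheral in $Y_j$, and peripheral loops are nontrivial in $M_Z$. This proves the claim.

Let $B^*$ be the $\delta$-neighbourhood of $B_W$. It meets only old cells. Call $j$ *good* if $Y_j\setminus B^*$ has a full component. The index 0 is good, and $\rho_0$ is injective by Lemma 4. If $j$ is good, the isotopy to $Y_{j+1}$ keeps that component off $B_W$. So $\rho_{j+1}$ is defined, and it agrees with $\rho_j$ up to conjugacy.

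By the claim and the choice of $Y_m$, some index is not good. Let $j$ be the first. Then $\rho_j=\rho_0$, and all cells are quiet for $Y_j$. Clean $Y_j$ to obtain $\Sigma$.

Each replaced disk has its boundary inside one cell. So the full component of $Y_j\setminus B_W$ stays connected and full when these disks are removed. Hence $\Sigma\setminus B_W$ has a full component, and it still induces $\rho_0$.

The new pieces of $\Sigma$ are $\pi_1$-injective in $U$. This is clear for annuli. Any other new piece lies in the full component, and $\rho_0$ is injective.

The new pieces also have $\xi<c$. Otherwise one of them would be full. Removing its caps and pushed disks would leave a full subsurface of $Y_j$ in new cells, and $j$ would be good.

Apply Lemma 5 to $X_1$ together with the cells of $B_W$, which does not change the old cells. There are countably many such $\Sigma$ up to isotopies preserving $B$ and $B_W$. Each class determines $\rho_0$ up to conjugacy and a homeomorphism of the surface. It therefore determines the homotopy class of $Y$ in $U$. By Lemma 4, it determines the isotopy class of $Y$ in $E$. ∎

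**Proof of Theorem B.** Let $X=Z$ be the set of cusps, of which there are at most $2g$. A connected essential surface in $M_Z\cong M$ with $|\chi|\le c$ can be made clean and of finite weight, by Lemmas 3 and 2. Its new pieces are $\pi_1$-injective. Lemma 5 and Proposition 6 give countably many classes. Disconnected surfaces are covered by (R6b). ∎

## 5. Strongly irreducible surfaces

This section is purely topological. The ambient manifold $V$ is compact and irreducible.

**Lemma 7.** No ball in the interior of $V$ contains both a $+$curve and a $-$curve of a strongly irreducible surface $Y$.

*Proof.* Suppose that the two curves lie in the interior of such a ball. A thin neighbourhood of the boundary sphere misses both curves. So it contains no curve of either sign, and it is quiet by Lemma 1. Hence $Y$ meets the sphere only in curves trivial in $Y$.

Then $Y$ is the union of some disks and the piece containing the $+$curve. So $Y$ is closed and has trivial image in $\pi_1V$, a contradiction. ∎

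**Lemma 8.** Let $\Sigma\subset V$ be a surface without closed components, in which every $+$curve meets every $-$curve. Suppose that a component $Y$ carries curves of both signs. Then $Y$ is strongly irreducible, and $N(Y)$ can be chosen disjoint from $R=\Sigma\setminus Y$ so that $R\cup\operatorname{Fr}N(Y)$ is incompressible.

*Proof.* Form $N(Y)$ in $V$ cut along $R$. Its frontier is incompressible there by (R7). A compressing disk for $R$ that misses $Y$ would give a disjoint pair of curves of opposite signs. So the union is incompressible.

In particular, compressing disks for $Y$ in $V$ can be moved off $R$. Hence $Y$ is strongly irreducible, and the region we formed is its characteristic region in $V$. ∎

Call a strongly irreducible surface $Y$ **small** if $N(Y)$ is one of the following:

- a solid torus, in which the curves $\partial Y$ are homotopically nontrivial;
- torus $\times\,I$, with $\partial Y$ essential and on one boundary torus;
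- $F\times I$, where $F$ is a frontier component with $\chi(F)<0$, and $\partial Y$ consists of horizontal curves in $\partial F\times I$.

**Lemma 9.** Given $N$ and $\partial Y$, the number of small surfaces $Y$ with $N(Y)=N$ and $|\chi(Y)|\le c$ is bounded in terms of $c$. Here we count up to isotopies of $N$ preserving $\partial Y$.

The solid torus case is a version of Scharlemann's local detection theorem [Sc].

*Proof.* If $Y$ is closed, use (R8). Assume $\partial Y\neq\emptyset$.

*The case $N=F\times I$ with $\chi(F)<0$.* Here $N$ is a handlebody, and the pair $(N,\partial Y)$ has boundedly many homeomorphism types. Fix one. Cut $N$ into balls along three parallel copies of a complete meridian system. Let $O_i$ be slightly larger open balls. Two that meet have a ball as their union.

Isotope $Y$, rel boundary, from a position with a $+$curve in some $O_i$ to a position with a $-$curve in some $O_i$. These are open conditions on the time. They are mutually exclusive by Lemma 7. So at some time all the $O_i$ are quiet.

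Trivial surgeries then make $Y$ meet the cutting disks in arcs and the balls in disks. The endpoints of the arcs are fixed, so there are finitely many possibilities.

*The other two cases.* Let $\Omega$ be a meridian disk or a spanning annulus of $N$. Choose it so that, on the flat torus containing $\partial Y$, the curves $\partial\Omega$ and $\partial Y$ are straight and of different slopes. Isotope $Y$ generically, rel boundary, from a position where $Y\cap\Omega$ contains a $+$curve to one where it contains a $-$curve.

Label the regular times as follows. Give the label $\pm$ if $Y\cap\Omega$ contains a $\pm$curve. Give it also if all intersection circles that bound disks in $\Omega$ are trivial in $Y$, and an outermost arc cuts off a disk on the $\pm$ side. Every regular time has a label. Therefore, at some time, two parallel copies of $\Omega$ carry opposite labels.

After trivial surgeries, an outermost $+$ arc $\alpha$ bounds a boundary-compressing disk across an annulus of $\partial N\setminus\partial Y$. Banding two copies of this disk along the annulus gives a $+$curve arbitrarily near $\alpha\cup\partial Y$. The curve is essential because $Y$ is not an annulus. The same holds for $-$ arcs. By strong irreducibility, both labels therefore come from arcs, say $\alpha$ and $\beta$.

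Boundary-compress along $\alpha$ and $\beta$. The result $Y'$ is incompressible. Indeed, a compressing curve for $Y'$ would be one for $Y$, and would miss the two curves just constructed. So $Y'$ consists of disks and annuli, and its boundary determines it up to boundedly many possibilities.

That boundary is obtained from $\partial Y$ by surgery along two disjoint straight arcs of the slope of $\partial\Omega$. Up to isotopy preserving $\partial Y$, there are boundedly many such pairs of arcs. Finally, $Y$ is recovered from $Y'$ by attaching the two dual bands. ∎

**Lemma 10.** Let $V$ be hyperbolic, of Heegaard genus at most $g'$. Let $Y_1,\dots,Y_r$ be disjoint strongly irreducible surfaces with essential boundary and $|\chi|\le c$. Suppose that each $Y_i$ has compressing disks on both sides that miss $Y_1,\dots,Y_{i-1}$. If no $Y_i$ is small, then $r$ is bounded in terms of $g',c$.

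*Proof.* We construct disjoint regions $N_r,\dots,N_1$ in that order. The inductive hypothesis is that $\bigcup_{k>i}\operatorname{Fr}N_k$ is incompressible in the complement of $Y_1\cup\dots\cup Y_i$.

The two disks for $Y_i$ can then be moved off the $N_k$ with $k>i$. Form $N_i$ by (R7) in the complement of these regions and of $Y_1,\dots,Y_{i-1}$.

Consider a compressing disk for $\bigcup_{k\ge i}\operatorname{Fr}N_k$ that misses $Y_1,\dots,Y_{i-1}$. By (R7), its boundary is not on $\operatorname{Fr}N_i$. So it misses $Y_i$, contradicting the inductive hypothesis. This completes the induction. At the end all frontiers are incompressible in $V$, so $N_i=N(Y_i)$.

Let $G$ be the union of the essential frontier components. The other frontier components are boundary-parallel annuli and tori. If $N_i$ lies in one of their parallelisms, then $Y_i$ is small. Otherwise $N_i$ is a component of $V$ cut along $G$, with some parallelisms removed. Each component of the cut manifold accounts for at most one such $i$.

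By (R1), all but boundedly many of these components are products between parallel components of $G$. For those, $Y_i$ is small. ∎

## 6. Counting closed strongly irreducible surfaces

We return to the sequence $M$.

**Proposition 11.** For each $h\ge2$, the closed strongly irreducible surfaces $S\subset M$ of genus $h$ fall into countably many isotopy classes.

We first treat a special position.

**Lemma 12.** Fix $s$, and let $Z$ be a single tube or a finite set of deep tubes. Suppose that $S$ meets the tori $\partial T_s$, $T\in Z$, in curves of finite total weight that are essential both in $S$ and in the tori. Suppose also that one complementary region $V$ of these tori contains disks of both signs.

Then their boundaries lie on one component $Y$ of $S\cap V$, and $Y$ is strongly irreducible in $V$. The surfaces $S$ for which $Y$ is small fall into countably many isotopy classes.

*Proof.* The pieces of $S$ are $\pi_1$-injective in $S$. So Lemma 1 gives curves of both signs for $S\cap V$ in $V$. These curves meet, so they lie on one component $Y$.

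Apply Lemma 8, or (R7) if $Y=S$. The pieces of $S$ outside $V$ are incompressible, since they miss both curves. Replacing $Y$ by $\operatorname{Fr}N(Y)$ thus gives a surface that is incompressible on each side of the tori and has finite topological type.

Outside the tubes there are countably many such surfaces, by (G3), Theorem B, (G2) and (R6b). Each extends over the tubes in finitely many ways. The region $N(Y)$ is one of finitely many complementary regions. Lemma 9 then gives finitely many possibilities for $Y$. ∎

*Proof of Proposition 11.*

**Step 1: cells chosen in advance.** For each finite set $Z$ of deep tubes, choose a longest sequence in $M_Z$ as in Lemma 10, with $c=2h-2$, whose members are not small and meet finitely many level 0 cells. A longest one exists by Lemma 10 and (G3). Call its members the *blockers* of $Z$.

Define finite sets $X_k$ of level 0 cells as follows. Put $X_0=\emptyset$, and let $Z_k$ be the set of deep members of $X_k$. Obtain $X_{k+1}$ from $X_k$ by adding all cells that meet a non-deep member of $X_k$ or a blocker of $Z_k$.

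**Step 2: labels.** By Lemma 3, the surface $S$ has a chain of positions of finite level 0 weight $W$, starting with a $+$disk in a tetrahedron and ending with a $-$disk in a tetrahedron. Fix $W$.

By Lemma 7, tetrahedra cannot contain disks of opposite signs at equal or consecutive indices. So we can pass to a subchain $S_0,\dots,S_m$, with $m\ge2$ and the same end conditions, in which all tetrahedra are quiet for $0<j<m$.

The *support* of a surface is the set of level 0 cells having an edge that it meets. Fix a finite $K$ exceeding the size of the support of any surface of weight at most $W$. Let $\mathcal T$ be the finite set of tubes $T$ such that $T_3$ meets a cell of $X_K$.

Let $L\ge1$ be a constant depending only on $W$, specified in Step 3. Let $X^*$ be the finite set of level 2 cells consisting of:

- the $T_2$ with $T\in\mathcal T$;
- the tetrahedra within distance $5L$ of a tetrahedron of $X_K$;
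- the tetrahedra meeting $T_3$ for a non-deep $T\in\mathcal T$.

Consider the following open *regions*:

1. the interiors of the level 0 tetrahedra;
2. $\operatorname{int}T_1$ for deep $T\in\mathcal T$, and $\operatorname{int}T_2$ for non-deep $T\in\mathcal T$;
3. for deep $T\in\mathcal T$, the *chunks*: a chunk is the interior of the union of those tetrahedra between $\partial T_1$ and $\partial T_2$ that lie in a given ball of radius $L$;
4. the complement $O$ of the cells of $X^*$.

Label $j$ with $\pm$ if some region contains a $\pm$disk for $S_j$.

**Step 3: an unlabelled index.** Suppose that all regions are quiet for some $S_j$. Then all level 1 cells are quiet. Clean $S_j$ at level 1, and call the result $S$. The regions of types 2, 3 and 4 remain quiet. We show that $T_2$ is quiet for each deep $T\in\mathcal T$.

Take a component of $S$ between $\partial T_1$ and $\partial T_2$. It consists of boundedly many disks. So its fundamental group is generated by loops passing through boundedly many tetrahedra.

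The collar is uniformly bilipschitz to a flat torus times an interval. Hence, for a suitable $L=L(W)$, the commutators of these generators die in a chunk. So do the boundary curves that are trivial on their tori. Chunks are quiet, so the component has abelian, hence cyclic, image in $\pi_1S$. Any boundary curve of it that is essential in $S$ has infinite order in $\pi_1M$, by (G2).

The pieces in $T_1$ are disks and incompressible annuli. Thus each component of $S\cap T_2$ becomes a disk or an annulus when its trivial boundary curves are filled in. In the annulus case its core has infinite order in $\pi_1M$. So $T_2$ is quiet.

Now clean $S$ at level 2. Since $O$ is quiet, the new pieces relative to $X^*$ are $\pi_1$-injective in $E(X^*)$. Lemma 5 and Proposition 6 give countably many possibilities for $S$.

**Step 4: every index is labelled.** Then two consecutive indices carry opposite labels. One of them lies strictly between $0$ and $m$. Call that surface $S$. All tetrahedra are quiet for $S$. Also, $S$ has a $+$disk and a $-$disk in the $\delta$-neighbourhoods of two regions.

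These neighbourhoods meet, by Lemma 1 and strong irreducibility. By Lemma 7, the two regions are not both tetrahedra. If neither region is $O$, both neighbourhoods lie in one $T_3$ with $T\in\mathcal T$. If one region is $O$, the choice of $X^*$ shows that the other is not of type 2, and that both neighbourhoods miss the cells of $X_K$. This leaves two cases.

*Case (a): both disks lie in $\operatorname{int}T_3$, with $T\in\mathcal T$.*

Let $a,b\subset\operatorname{int}T_3$ be the curves given by Lemma 1. A thin neighbourhood of $\partial T_3$ misses both, so it is quiet. We can therefore use trivial surgeries to remove all curves of $S\cap\partial T_3$ that are trivial on the torus. This affects neither the two disks nor $a,b$.

By Lemma 7, no meridian disk of $T_3$ misses $a\cup b$. So the remaining curves are essential in $S$, and Lemma 12 applies with $Z=\{T\}$.

For the same reason, the incompressible surface $\operatorname{Fr}N(Y)\subset T_3$ has no disk component. It therefore consists of annuli and tori, and $Y$ is small. Since $\mathcal T$ is finite, there are countably many such $S$.

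*Case (b): both disks miss the cells of $X_K$.*

Choose $k<K$ such that no cell of $X_{k+1}\setminus X_k$ is in the support of $S$. Put $Z=Z_k$, and let $Q$ be the complement of the cells of $X_{k+1}$. Then $Q$ contains both disks and misses the blockers of $Z$.

Suppose that $S$ meets an edge $e\subset\operatorname{Fr}Q$. Each cell around $e$ is in $X_k$ or outside $X_{k+1}$, and both kinds occur. Those in $X_k$ are deep, by the definition of $X_{k+1}$. So $e\subset\partial T_0$ for some $T\in Z$, and all tetrahedra around $e$ lie outside $X_{k+1}$. Consequently, each component of $S\cap\operatorname{Fr}Q$ is a closed curve in a face or a closed curve on some $\partial T_0$ with $T\in Z$.

By Lemma 1, the boundaries of both disks lie in one component $H$ of $S\cap Q$, and $H$ contains curves of both signs. The closed curves in faces are trivial in $S$, since tetrahedra are quiet. The curves that are trivial on a torus $\partial T_0$, $T\in Z$, are also trivial in $S$, as in case (a).

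Remove by trivial surgeries all closed curves in faces of $\operatorname{Fr}Q$, and all trivial curves on these tori. The two disks are unaffected. The surface $H$, with its caps, becomes a component $Y$ of $S\cap M_Z$. The remaining curves on the tori are essential in $S$ by (G2). So Lemma 12 applies, and $Y$ is strongly irreducible in $M_Z$.

The surface $Y$ misses the blockers. Indeed, its caps near faces lie in $Q$. Each other cap is parallel to a disk on some $\partial T_0$ whose boundary misses the blockers. That disk misses them too, because their boundary curves are essential.

Apply Lemma 1 in the complement of the blockers. It shows that $Y$ compresses on both sides there.

By (G2), $Y$ has finite weight. Remove its remaining closed curves in faces by trivial surgeries. These faces lie in $Q$, so this is an isotopy in the complement of the blockers. Afterwards $Y$ meets only finitely many cells.

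If $Y$ were not small, it would extend the sequence of blockers of $Z$. That sequence was chosen longest, so $Y$ is small. Lemma 12 gives countably many possibilities for $S$ for each $k$. ∎

## 7. Proof of Theorem A

A reducible splitting of an irreducible manifold is stabilized, and stabilization is unique up to isotopy. So it suffices to bound the number of irreducible splittings of genus at most $g$. By (R8), it suffices to bound the number of generalized splittings described there.

The thin levels consist of boundedly many essential surfaces of bounded genus and boundedly many boundary-parallel tori. By Theorem B and (R6b), their union has boundedly many isotopy classes. Fix one. There are boundedly many ways to order the complementary pieces and to assign sides to their Heegaard surfaces.

It remains to bound the number of thick surfaces in each piece $H$, up to isotopy *in $H$*. If $H$ is a product, use (R8). Otherwise the thick surface is strongly irreducible in $H$. It is also strongly irreducible in $M$, because $\partial H$ is incompressible. By Proposition 11 and the principle of §3, there are boundedly many such surfaces up to isotopy in $M$.

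Suppose that two of them, $S$ and $S'$, satisfy $\phi(S)=S'$ with $\phi$ isotopic to the identity of $M$. After shrinking $H$ by a collar, both $H$ and $\phi(H)$ are characteristic regions of $S'$. By (R7), we may assume that $\phi(H)=H$.

Then $\phi$ acts on $\pi_1H$ as conjugation by an element of its normalizer in $\pi_1M$. Since $H$ is not a product, no boundary component carries all of $\pi_1H$. So $\pi_1H$ fixes only one vertex of the Bass–Serre tree dual to $\partial H$, and it is its own normalizer.

Thus $\phi|_H$ preserves orientation and induces an inner automorphism. If $H$ is closed, then $H=M$ and there is nothing to prove. Otherwise $\phi|_H$ is isotopic to the identity by [Wa, Theorem 7.1]. Hence $S$ and $S'$ are isotopic in $H$. ∎
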